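\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\mc}{\mathcal}
\newcommand{\e}{\varepsilon}
\newcommand{\te}{\theta}
\newcommand{\la}{\lambda}
\newcommand{\pt}{\partial}
\newcommand{\vp}{\varphi}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{From Quantization to Ultrafast Diffusion\\ in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We add a small Brownian noise to the gradient flow of the quantization energy of $N$ points on the torus. In every dimension and for every smooth positive density, we prove that the empirical measure converges, uniformly in time, to the solution of a weighted ultrafast diffusion equation as $N\to\infty$ and then the noise vanishes. The points need not be close to a lattice, and they become asymptotically optimal quantizers. For well-prepared data the temperature may tend to zero at any rate slower than $1/\log N$. In the plane this rate is sharp: at lower temperatures, and for the deterministic flow, the conclusion is false.
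\end{abstract}

\tableofcontents

\section{Introduction}

\subsection*{The static problem}

Let $\rho$ be a smooth positive probability density on $\T^d=\R^d/\mathbb Z^d$. The least quadratic Monge--Kantorovich cost between $\rho$ and a probability measure carried by $x^1,\dots,x^N$ is
$$
F_N(x^1,\dots,x^N):=\int_{\T^d}\min_{1\le i\le N}|y-x^i|^2\rho(y)\,dy .
$$
Set $r:=2/d$ and $e_N:=N^rF_N$. By Zador's theorem \cite[Theorem 6.2]{GL}, the limit
\begin{equation}\label{zador}
Q:=\lim_{k\to\infty}k^r\min_{x^1,\dots,x^k}\int_{[0,1]^d}\min_i|y-x^i|^2\,dy
\end{equation}
exists and is positive. It equals $1/12$ if $d=1$ and $5/(18\sqrt3)$ if $d=2$. For $d\ge3$, neither its value nor the shape of the optimal configurations is known. As a function of the empirical measure, $e_N$ $\Gamma$-converges to
$$
\mc F[f]:=Q\int_{\T^d}\frac{\rho}{f^r}\,dx
$$
(see \cite{BJR}). In particular $\min e_N\to\mc F[f_\infty]$, where $f_\infty$ is the probability density proportional to $m:=\rho^{1/(1+r)}$.

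\subsection*{The dynamical problem}

Caglioti, Golse and Iacobelli \cite{CGI1} proposed to reach the optimal distribution by following the gradient flow of $F_N$, and to describe this flow for large $N$ by a partial differential equation. The natural candidate is the Wasserstein gradient flow of $\mc F$, that is, the ultrafast diffusion equation
\begin{equation}\label{pde}
\pt_tf=-rQ\,\dv\Big(f\,\nabla\frac{\rho}{f^{r+1}}\Big).
\end{equation}
They justified the limit, uniformly in time, when $d=1$, $\rho$ is $C^2$-close to a constant, and the points start near a smooth image of a grid. Equation \eqref{pde} has since been studied in \cite{I} and, in all dimensions, in \cite{IPS}.

For $d\ge2$, the work on the particle system has been perturbative. It concerns the uniform density and small deformations of the triangular lattice \cite{CGI2} or of the body-centered cubic lattice \cite{AI,LX}. The limit energies in \cite{CGI2,AI} depend on the whole deformation gradient, and do not lead to \eqref{pde}. To our knowledge, \eqref{pde} has not been derived from the quantization dynamics in any dimension $d\ge2$.

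\subsection*{The role of the noise}

There is a real obstruction. A crystal resists shear, while \eqref{pde} describes a fluid. We show that this obstruction defeats the deterministic flow in the plane, and that an arbitrarily small noise removes it in every dimension. We consider
\begin{equation}\label{sde}
dx^i=-N^{1+r}\,\nabla_{x^i}F_N\,dt+\sqrt{2\te}\,dB^i,\qquad i=1,\dots,N,
\end{equation}
where the $B^i$ are independent Brownian motions and $\te$ is the temperature. For $d=1$ the time scale $N^{1+r}=N^3$ is that of \cite{CGI1}. We write $\mu^N_t:=\frac1N\sum_i\delta_{x^i(t)}$, and $e_N(t)$ for the rescaled energy at time $t$.

\subsection*{Statement of the results}

Let $k_j$ be the number of points within distance $N^{-1/d}$ of $x^j$, including $x^j$. We assume that the initial points are deterministic and satisfy
\begin{equation}\label{H}
\mu^N_0\rightharpoonup f_0,\qquad \sup_N\Big(e_N(0)+\frac1N\sum_{j=1}^N\log k_j\Big)<\infty,
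\end{equation}
where $f_0$ is a smooth positive probability density. Smooth diffeomorphic images of a grid satisfy \eqref{H}. For independent samples from $f_0$ the bracket has bounded expectation, so by conditioning our first theorem also covers them, with convergence in probability.

Let $f_t$ be the solution of \eqref{pde} starting from $f_0$, let $MK_1$ be the Monge--Kantorovich distance of exponent one, and set
$$
\mc D_N(\te,t_0):=\sup_{t\ge0}\E\,MK_1(\mu^N_t,f_t)+\sup_{t\ge t_0}\E\big|e_N(t)-\mc F[f_t]\big| .
$$

\begin{thm}\label{main1}
Let $d\ge1$ and assume \eqref{H}. Then, for every $t_0>0$,
$$
\lim_{\te\to0^+}\ \limsup_{N\to\infty}\ \mc D_N(\te,t_0)=0 .
$$
\end{thm}

Thus the energy drops at once to the least value compatible with the macroscopic density, which then follows \eqref{pde}. The theorem does not say how large $N$ must be in terms of $\te$. We can be precise for \emph{well-prepared} data, meaning that $e_N(0)\to\mc F[f_0]$.

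\begin{thm}\label{main2}
Let $d\ge1$, and assume that the data satisfy \eqref{H} and are well prepared. If
$$
\te_N\to0\qquad\text{and}\qquad \te_N\log N\to\infty,
$$
then $\mc D_N(\te_N,0)\to0$.
\end{thm}

The condition $\te_N\log N\to\infty$ cannot be replaced by $\liminf\te_N\log N>0$, as the next result shows.

\begin{thm}\label{main3}
Let $d=2$ and $\rho=1+\e\cos2\pi x_1$. Let $N=2kl\to\infty$ with $l/k\to\sqrt3$, and start from the lattice generated by $(\frac1{2k},\frac1{2l})$ and $(0,\frac1l)$. These data satisfy \eqref{H} with $f_0\equiv1$ and are well prepared. There are $\e_0,C>0$ such that, if $0<\e\le\e_0$ and $0\le\te_N\log N\le\e^2$, then
$$
\limsup_{N\to\infty}\ \sup_{0\le t\le1}\Big|\,2\,\E\!\int\cos(2\pi x_1)\,d\mu^N_t-\frac{5\e}{13}\Big(1-e^{-\frac{52}5\pi^2Qt}\Big)\Big|\le C\e^2 .
$$
If $\te_N=0$, the same holds with the supremum taken over all $t\ge0$.
\end{thm}

The same Fourier coefficient of $f_t$ is $\frac\e2(1-e^{-8\pi^2Qt})+O(\e^2)$, and that of $f_\infty$ is $\frac\e2+O(\e^2)$. So for small $\e$ the limit is not \eqref{pde}, and the deterministic flow never approaches the optimal distribution. With noise, Theorem \ref{main1} and the convergence of $f_t$ to $f_\infty$ give the opposite conclusion.

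\begin{cor}
Assume \eqref{H}. For every $\delta>0$ there are $T,\te_0>0$ such that, for $0<\te\le\te_0$ and $N\ge N_0(\te)$,
$$
\E\,F_N\big(x^1(t),\dots,x^N(t)\big)\le(1+\delta)\min F_N\qquad\text{for all }t\ge T .
$$
\end{cor}

We follow the general plan of the entropy method of Guo, Papanicolaou and Varadhan \cite{GPV}. For Brownian particles with pair interactions, see \cite{Va} in dimension one, and \cite{U,BL} in higher dimension under further hypotheses. Here the interaction involves arbitrarily many particles, has unbounded range, and does not prevent particles from piling up. We must therefore show that mass does not collect in clusters and that energy does not collect in large empty regions. We then prove that the stress is isotropic, a dynamical counterpart of a theorem of Zamir and Feder on optimal lattices \cite{ZF}. Of optimal configurations we use only \eqref{zador}. Theorem \ref{main3} builds on the expansion of the lattice energy in \cite{CGI2}. Its static precursor is Gersho's remark \cite{G} that a smoothly deformed lattice is in general not optimal when $d\ge2$.

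Section \ref{s:prel} contains the basic identities for the two flows, and Section \ref{s:loc} the consequences of a bound on the dissipation. The three theorems are proved in Sections \ref{s:gen}, \ref{s:wp} and \ref{s:cold}. The appendix contains a lemma on divergence-free matrix fields. Until Section \ref{s:cold} we assume $0<\te\le1/2$. Constants $c,C$ never depend on $N$ or $\te$.

\section{Preliminary results}\label{s:prel}

\subsection{The discrete gradient flow}

Let $\la:=N^{1/d}$. We dilate space by $\la$ and use the time $s=\la^2t$. The particles $x_i:=\la x^i$ lie in the torus $\T_\la$ of volume $N$, and we also view $X=(x_i)$ as a periodic subset of $\R^d$. We still write $\rho$ for $\rho(\cdot/\la)$. Let $z(y)$ be the shortest vector from a particle to $y$, and set
$$
w:=\rho|z|^2,\qquad M:=\rho\,z\otimes z,\qquad n:=\sum_i\delta_{x_i},\qquad H:=\int_{\T_\la}w=Ne_N .
$$
On $\T^d$ we put $w^N(x):=w(\la x)$. Equation \eqref{sde} becomes
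$$
dX=-\nabla H\,ds+\sqrt{2\te}\,dB .
$$
The function $H$ is Lipschitz, and differentiable where the particles are distinct. Moving the particles while keeping the cells fixed gives an upper bound for $H$. Hence $H$ is semiconcave and $\Delta H\le2dN$.

The \emph{stress} is the symmetric matrix-valued measure $A$ defined by
$$
\int G:dA:=\int\Big(w(y)\tr G(y)+2\int_0^1M(y):G(y-\tau z(y))\,d\tau\Big)dy .
$$
Note that $A\ge w\,\Id$ and that $\tr A$ has mass $(d+2)H$. For a smooth vector field $\xi$ on $\T_\la$ let
$$
D_\xi:=\sum_i\xi(x_i)\cdot\nabla_i,\qquad V_\xi:=D_\xi H-\te\int\dv\xi\,dn .
$$

\begin{lem}\label{l:var}
With $\Gamma:=|D\xi|^2+|\xi||D^2\xi|+\la^{-2}|\xi|^2$, we have
\begin{equation}\label{virial}
D_\xi H=\int D\xi:dA+\int w\,\xi\cdot\nabla\log\rho,\qquad D_\xi V_\xi\le C\int\Gamma\,d(\tr A+n),
\end{equation}
where the inequality holds in the sense of distributions along the flow of $\xi$.
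\end{lem}

\begin{proof}
Let $\Theta_\tau$ be the flow of $\xi$. Transporting the cells together with the particles gives
$$
H(\Theta_\tau X)\le\int|\Theta_\tau(y)-\Theta_\tau(y-z(y))|^2\,\rho(\Theta_\tau y)\det D\Theta_\tau(y)\,dy ,
$$
with equality at $\tau=0$. We write differences between $y$ and $y-z(y)$ as integrals over the segment joining them. The first derivatives at $\tau=0$ agree, which is the identity. By Cauchy--Schwarz, the second derivative of the right side is at most $C\int\Gamma\,d\tr A$. Since the left side is semiconcave and $|\xi\cdot\nabla\dv\xi|\le C\Gamma$, the inequality follows.
\end{proof}

For a vector field $\xi$ on $\T^d$ we set $\mc V(\xi):=N^{-1}V_{\la\xi(\cdot/\la)}$, so that $|\mc V(\xi)|\le C\|\xi\|_{C^1}(1+e_N)$. For smooth $\vp$, It\^o's formula reads
\begin{equation}\label{ito}
d\int\vp\,d\mu^N_t=-\mc V(\nabla\vp)\,dt+\frac{\sqrt{2\te}}N\sum_i\nabla\vp(x^i)\cdot dB^i .
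\end{equation}

We label the particles at random, so that their law is symmetric. The drift is bounded, so the equation is well posed. At positive times the law has a positive Lipschitz density $p$ with respect to the uniform probability $dX$ on $\T_\la^N$. For any such density define
$$
h:=p\,e^{H/\te},\qquad v_i:=\te\nabla_i\log h,
$$
and the free energy and its dissipation
$$
\mc G:=\frac1N\E[H+\te\log p]\ \ge\ \E e_N,\qquad \mc I:=\frac{\la^2}N\E\sum_i|v_i|^2 .
$$
The generator is symmetric in $L^2(e^{-H/\te}dX)$. Hence $\int p^2e^{H/\te}dX$ is nonincreasing along the flow, and $d\mc G/dt=-\mc I$. For bounded Lipschitz $G=G(X)$, an integration by parts gives
\begin{equation}\label{ibp}
\E[G\,V_\xi]=\E\Big[G\sum_i\xi(x_i)\cdot v_i\Big]+\te\,\E[D_\xi G].
\end{equation}

\begin{lem}\label{l:apriori}
Let the process start from a configuration $X$, and set
$$
\mc S(X):=e_N(X)+\frac{2\te}N\sum_j\log k_j+C\te\log\frac1\te
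$$
with $C$ large. Then $\E e_N(t)\le\mc S(X)$ for all $t\ge0$. For $t\ge\la^{-2}$ and $a>0$,
$$
\mc G(t)\le\mc S(X),\qquad \PP\big(e_N(t)>\mc S(X)+a\big)\le e^{-Na}.
$$
\end{lem}

\begin{proof}
For $s\le1$, It\^o's formula and $\Delta H\le 2dN$ give $\E e_N\le e_N(X)+2d\te$. Let $Y_s=X+\sqrt{2\te}B_s$. By Girsanov's theorem and the same bound, the law of our process on $[0,1]$ has density at most
$$
\exp\Big(-\frac1{2\te}\int_0^1\nabla H(Y)\cdot dY\Big)\le\exp\Big(\frac{H(X)-H(Y_1)}{2\te}+dN\Big)
$$
with respect to the law of $Y$.

Let $\gamma$ be the heat kernel of $\T_\la$ at time $\te$. The measure $\sum_j\delta_{x_j}/k_j$ gives mass at most one to every set of diameter one, so $\sum_j\gamma(y-x_j)/k_j\le C\te^{-d/2}$. The symmetrized density of $Y_1$ is therefore
$$
\frac{N^N}{N!}\sum_{\pi}\prod_i\gamma(y_i-x_{\pi(i)})\le e^N\prod_jk_j\,\prod_i\sum_j\frac{\gamma(y_i-x_j)}{k_j}\le(C\te^{-d/2})^N\prod_jk_j .
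$$
Hence $\int p^2e^{H/\te}dX\le e^{N\mc S(X)/\te}$ at $s=1$, and so at all later times. Jensen's inequality gives the bound on $\mc G$. Cauchy--Schwarz gives $\E e^{H/2\te}\le e^{N\mc S(X)/2\te}$, and with it the tail bound.
\end{proof}

Under \eqref{H}, the lemma and \eqref{ito} yield
\begin{equation}\label{equi}
\int_{\la^{-2}}^\infty\mc I\,dt\le C,\qquad \E\Big|\int\vp\,d(\mu^N_t-\mu^N_{t'})\Big|\le C_\vp\Big(|t-t'|+\frac1N\Big).
\end{equation}

\subsection{The continuous gradient flow}

For a density $\nu$ write $w_\nu:=Q\rho\nu^{-r}$, and let $\mc L\vp:=m^{-1}\dv(m\nabla\vp)$. In the variable $u=f/m$ of \cite{CGI1}, equation \eqref{pde} reads $\pt_tu=-(1+r)Q\,\mc L(u^{-r})$. By the maximum principle and parabolic regularity, $f$ is smooth and stays between two positive constants. Moreover $f_t\to f_\infty$ in $L^2$ (see \cite{IPS}). With $\psi:=rQ\rho f^{-r-1}=rQu^{-r-1}$ we also have $\pt_tu+\nabla\psi\cdot\nabla u=-u\mc L\psi$. Consequently
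\begin{equation}\label{weak}
\int\vp\,\pt_tf=-(1+r)\int w_f\,\mc L\vp,\qquad \pt_t\psi+|\nabla\psi|^2=(1+r)\psi\,\mc L\psi .
\end{equation}
We compare a configuration with $f$ through the signed measure
$$
\mc K^N:=w^N+\psi\,\mu^N-(1+r)w_f,\qquad \int d\mc K^N=e_N-\mc F[f]+\int\psi\,d(\mu^N-f).
$$

\begin{lem}\label{l:lower}
\emph{(i)} If $\mu^N\rightharpoonup\nu\,dx+\mu^{\rm sing}$ and $w^N\rightharpoonup\omega$ as measures, then $\omega\ge w_\nu\,dx$.

\emph{(ii)} Let $f$ range over $\{f_t\}_{t\le T}\cup\{f_\infty\}$, and $\chi\ge1$ over a compact subset of $C(\T^d)$. For every $\delta>0$, all large $N$ and all configurations,
$$
\int\chi\,d\mc K^N\ge-\delta,\qquad MK_1(\mu^N,f)+|e_N-\mc F[f]|\le\delta+C_\delta\int d\mc K^N .
$$
\end{lem}

\begin{proof}
(i) Since $e_N$ is bounded, the largest distance from a point of $\T^d$ to the configuration tends to zero. So at most $N(\mu(\Lambda)+o(1))$ cells meet a closed cube $\Lambda$, where $\mu=\lim\mu^N$. By \eqref{zador}, $\omega(\Lambda)\ge Q\,|\Lambda|^{1+r}\mu(\Lambda)^{-r}\min_\Lambda\rho$. Now let $\Lambda$ shrink to a point.

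(ii) If $\int\chi\,d\mc K^N$ is bounded above along a sequence, so is $e_N$. By (i), every limit of $\mc K^N$ is at least $(w_\nu+\psi\nu-(1+r)w_f)\,dx+\psi\mu^{\rm sing}$. By strict convexity the bracket is nonnegative, and it vanishes only where $\nu=f$. This gives the first inequality. It also shows that $\int d\mc K^N\to0$ forces $MK_1(\mu^N,f)\to0$, from which the second follows.
\end{proof}

\section{Local equilibrium}\label{s:loc}

Let $\te=\te_N$ satisfy $\te_N\log N\to\infty$; a constant temperature is allowed. We call a sequence of symmetric laws with positive Lipschitz densities \emph{admissible} if, for some $C_1$,
$$
\mc I\le C_1,\qquad \PP(e_N>C_1+a)\le e^{-Na}\quad\text{for all }a>0 .
$$
The functional $\mc I$ is convex in $p$. By Lemma \ref{l:apriori} and \eqref{equi}, the law of our process at a uniformly chosen time in $[\la^{-2},T]$ is therefore admissible, with $C_1$ independent of $\te$.

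Throughout this section we fix an admissible sequence. For a random function or measure $u$ on $\T_\la$ we write $\langle u\rangle:=N^{-1}\E\int u$.

\subsection{Clusters and holes}

Let $H^{(i)}\ge H$ be the energy after the removal of particle $i$, and let
$$
g_i:=\sqrt h\,e^{-H^{(i)}/2\te}.
$$
Since $H^{(i)}$ does not depend on $x_i$,
\begin{equation}\label{gi}
\int g_i^2\,dX\le1,\qquad\int|\nabla_ig_i|^2\,dX\le\int|\nabla_i\sqrt h|^2e^{-H/\te}dX=\frac{\mc I}{4\te^2\la^2}.
\end{equation}

\begin{lem}\label{l:clusters}
For all $K\ge1$ we have $\PP(k_1\ge K)\le C\te^{-2}K^{-1/d}$.
\end{lem}

\begin{proof}
Let $d_i$ be the distance from $x_i$ to the other particles, let $a_i:=H^{(i)}-H$, and let $\tau\le1$. On the cell of $x_i$, removing $x_i$ increases $|z|$ by at most $d_i$. Hence $\sum_{d_i\le\tau}a_i\le C\tau(N+H)$, and
$$
\PP(d_1\le\tau,\ a_1>\te)\le C\tau/\te .
$$
Where $a_1\le\te$ we have $p\le e\,g_1^2$. For fixed $x_2,\dots,x_N$, the condition $d_1\le\tau$ confines $x_1$ to a fraction at most $C\tau^d$ of the torus. The embedding $W^{1,1}\subset L^{d/(d-1)}$, applied to $g_1^2$ in the variable $x_1$, gives
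$$
\PP(d_1\le\tau,\ a_1\le\te)\le C\tau\int\big(g_1^2+\la^2|\nabla_1g_1|^2\big)dX\le C\tau\te^{-2}.
$$
Take $\tau=C'K^{-1/d}$ with $C'$ large; if $\tau>1$ there is nothing to prove. In a unit ball with at least $K$ particles, at least half of them have $d_i\le\tau$. The particles with $k_j\ge K$ can be covered by such balls with bounded overlap. Thus $\PP(k_1\ge K)\le C\,\PP(d_1\le\tau)$.
\end{proof}

Let $n_K$ be the part of $n$ formed by the particles with $k_j\ge K$. Then $n-n_K$ has mass at most $CK$ in each unit ball, and
\begin{equation}\label{nK}
\langle n_K\rangle\le C\te^{-2}K^{-1/d},\qquad \langle\te n_K\rangle\le CK^{-1/2d},\qquad \E\log k_1\le C\log\frac1\te .
\end{equation}
The second bound uses $\langle n_K\rangle\le\langle n_K\rangle^{1/2}$.

\begin{lem}\label{l:holes}
We have $\displaystyle\lim_{R\to\infty}\limsup_{N\to\infty}\,\langle w\,1_{\{|z|>R\}}\rangle=0$.
\end{lem}

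\begin{proof}
Write $u_\sigma:=e^{\sigma\Delta}u$ and $Y:=\dv(A-\te n\,\Id)$. We first show that
\begin{equation}\label{Ybound}
\langle|Y_\sigma|\rangle\le C\big(\la^{-1}+\sigma^{-\frac12-\frac d4}\big)\qquad\text{for }1\le\sigma\le\la^2 .
\end{equation}
For $b>0$, apply \eqref{ibp} with $G$ equal to $V_\xi/b$ truncated to $[-1,1]$. The truncation is nondecreasing, so \eqref{virial} bounds the distribution $D_\xi G$ from above, which is all that is needed. As $|V_\xi|\le b+GV_\xi$,
$$
\E|V_\xi|\le b+\E\sum_i|\xi(x_i)||v_i|+\frac Cb\,\E\int\Gamma\,d(\tr A+n).
$$
Let $\xi$ be a coordinate vector times the heat kernel at time $\sigma$ centered at $x$. Then $\int\Gamma\le C\sigma^{-1-d/2}$, and $V_\xi$ is a component of $(w\nabla\log\rho-Y)_\sigma(x)$. Averaging over $x$ and taking $b=\sigma^{-1/2-d/4}$ proves \eqref{Ybound}.

Fix $\sigma\ge2$ and define
$$
E:=\te n_\sigma\Id-\int_\sigma^\infty DY_{\sigma'}\,d\sigma',\qquad\text{so that}\qquad\dv(A_\sigma-E)=0 .
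$$
By \eqref{Ybound}, the part of the integral with $\sigma'\le\kappa^2\la^2$ has $\langle|\cdot|\rangle\le C(\kappa+\sigma^{-d/4})$. The rest is bounded pointwise by $C_\kappa(1+e_N)$. Given $\delta>0$, choose $\kappa$ small and $\sigma$ large, and use the second bound in \eqref{nK}. We find $K_0$ such that, on the event $\{e_N\le C_1+1\}$,
$$
|E|\le K_0+E'\qquad\text{with }E'\ge0,\quad\langle E'\rangle\le\delta .
$$
We apply Lemma \ref{l:app} to $(w_\sigma,A_\sigma,E)$ on the event where $e_N\le C_1+1$ and $\fint(\tr A_\sigma+|E|+1)\le b$. For $b$ large, the complement of this event contributes at most $\delta+o(1)$ to $\E e_N$. Hence, for some $K$,
$$
\limsup_{N\to\infty}\,\langle w_\sigma1_{\{w_\sigma>K\}}\rangle\le3\delta .
$$
Finally let $R$ be large in terms of $K$ and $\sigma$. If $|z(y)|>R$, then $w_\sigma>K$ on $B(y,R/4)$, and this ball carries at least half of the heat kernel centered at $y$. Therefore $\int w1_{\{|z|>R\}}\le2\int w_\sigma1_{\{w_\sigma>K\}}$.
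\end{proof}

\subsection{Comparison with Gibbs measures}

Let $U$ be a union of $k$ cubes $\Lambda_j$ of side $L\ge1$, of any orientation, whose concentric dilates $5\Lambda_j$ are disjoint. Let $\mc A_U$ be the event that every point of every $\pt(3\Lambda_j)$ is at distance less than $L$ from a particle. It depends only on the particles outside $U$. On $\mc A_U$, the cell of a particle in $\Lambda_j$ cannot meet $\pt(3\Lambda_j)$, so by convexity it stays in $3\Lambda_j$. If $H^{\rm out}$ is the energy of the outside particles alone, it follows that
\begin{equation}\label{osc}
H^{\rm out}-C_{k,L}\le H\le H^{(i)}\le H^{\rm out}\qquad\text{on }\mc A_U,\text{ whenever }x_i\in U .
\end{equation}
Given the set $J$ of labels of the particles in $U$ and the positions of all the others, the \emph{Gibbs measure in $U$} is the probability on $U^J$ with density proportional to $e^{-H/\te}$.

\begin{lem}\label{l:block}
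For $x\in\T_\la$ let $\mc B_x\subset\mc A_{x+U}$ be an event, measurable jointly in $x$, to which every Gibbs measure in $x+U$ gives probability at most $\gamma\le1$. Then
$$
\fint\PP(\mc B_x)\,dx\le4\gamma+e^{C_{k,L}/\te}\Big(\frac{\operatorname{diam}U}\la\Big)^2 .
$$
\end{lem}

\begin{proof}
Given $J$ and the outside positions, let $\bar g$ be the Lebesgue average of $\sqrt h$ over $(x+U)^J$. Put
$$
\delta_x:=\int_{\mc A_{x+U}}(\sqrt h-\bar g)^2e^{-H/\te}\,dX .
$$
The Efron--Stein inequality on $(x+U)^J$ and \eqref{osc} give
$$
\delta_x\le e^{C_{k,L}/\te}\sum_i\int1_{\{x_i\in x+U\}}\fint_{x+U}\big(g_i(X)-g_i(X^{i\to y})\big)^2dy\,dX ,
$$
where $X^{i\to y}$ is $X$ with $x_i$ moved to $y$. After averaging in $x$, the $i$-th term of the sum is at most $N^{-1}|U|(\operatorname{diam}U)^2\int|\nabla_ig_i|^2dX$, which is controlled by \eqref{gi}. To conclude, note that
$$
\PP(\mc B_x)\le2\delta_x+2\int_{\mc B_x}\bar g^2e^{-H/\te}\le2\delta_x+2\gamma\int_{\mc A_{x+U}}\bar g^2e^{-H/\te}\le4\gamma+6\delta_x .\qedhere
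$$
\end{proof}

To use this lemma we modify configurations inside $U$, and we need to bound the cost of cutting. Cut the torus along the boundaries of the cubes, and possibly cut each cube along a hyperplane through its center. Let $z'(y)$ be the shortest vector to $y$ from a particle in the same piece as $y$. Call a cube $\Lambda$ \emph{$K$-good} if $\int_{5\Lambda}w\le KL^d$. On average over translations, a cube fails to be $K$-good with probability at most $C/K$.

\begin{lem}\label{l:cut}
Fix $k$ and $K$, and let $L$ be large. There is a deterministic neighborhood $\Sigma$ of the cuts, with $|\Sigma|=o(L^d)$ as $L\to\infty$, with the following property. If all cubes of $U$ are $K$-good, then $\mc A_U$ holds and
$$
\int_{\{z'\ne z\}}\rho|z'|^2\le\beta:=C\int_\Sigma w .
$$
On average over translations of $U$, we have $\E\beta=o(L^d)$.
\end{lem}

\begin{proof}
Since $|z|$ is $1$-Lipschitz, on each $4\Lambda_j$ we have $|z|\le R:=C(KL^d)^{1/(d+2)}=o(L)$. So $\mc A_U$ holds, and $z'=z$ at distance greater than $R$ from the cuts. Let $y$ be within distance $R$ of a cut, and let $\ell:=\min(|z'(y)|,L/2)$. The piece of $y$ contains a ball of radius $c\ell$ inside $B(y,\ell)$, and this ball contains no particle. Thus $\ell\le CR$, and
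$$
|z'(y)|=\ell\le C\fint_{B(y,\ell)}|z| .
$$
The Hardy--Littlewood maximal inequality in $L^2$ gives the claim, with $\Sigma$ the $CR$-neighborhood of the cuts.
\end{proof}

\subsection{Isotropy of the stress}

\begin{prop}\label{p:iso}
As $N\to\infty$,
$$
\E\sup_{\|\xi\|_{C^2(\T^d)}\le1}\Big|\mc V(\xi)-(1+r)\int w^N\,\frac{\dv(m\xi)}m+\te\int\dv\xi\,d\mu^N\Big|\to0 .
$$
\end{prop}

\begin{proof}
Let $d\ge2$. Fix an orthonormal frame $(\mathbf e_j)$ and a cube $\Lambda$ of side $L$ parallel to it, with coordinates $y_j$ centered in the cube. Let $0<\e\le K/2$ and $\tau:=\e/K$. Define $S:\Lambda\to\Lambda$ by
$$
S(y):=y+\Big(\tau y_2-\frac L2\operatorname{sign}(y_1+\tau y_2)\Big)\mathbf e_1 .
$$
On each line parallel to $\mathbf e_1$ this is a translation modulo $L$. So $S$ is a measure-preserving bijection, and it is an affine shear on each side of the hyperplane $y_1+\tau y_2=0$.

Apply $S$ to the particles in $\Lambda$, and compare each point $S(y)$ with the particle $S(y-z'(y))$. If $\Lambda$ is $K$-good, Lemma \ref{l:cut} gives
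\begin{align*}
H(SX)&\le\int_{\Lambda^c}\rho|z'|^2+\int_\Lambda\rho(Sy)\,|z'+\tau z_2'\mathbf e_1|^2dy\\
&\le H(X)+2\tau\int_\Lambda M_{12}+\Big(\tau^2+\frac{CL}\la\Big)KL^d+C\beta .
\end{align*}
Let $\mc B$ be the event that $\Lambda$ is $K$-good, $C\beta\le\e^2L^d/4K$, and $\fint_\Lambda M_{12}\le-\e$. On $\mc B$, for large $N$, the map $S$ lowers $H$ by at least $\e^2L^d/2K$. Since $S$ preserves the measure on $\Lambda^J$, every Gibbs measure gives $\mc B$ probability at most $e^{-\e^2L^d/K}$. The error term in Lemma \ref{l:block} tends to zero, because $\te\log N\to\infty$.

Let $N$, $L$ and $K$ tend to infinity, in this order, and repeat the argument with $-\mathbf e_2$ in place of $\mathbf e_2$. We find that $\fint_{x+\Lambda}M_{12}\to0$ in probability for a uniform point $x$, as $N\to\infty$ and then $L\to\infty$. By Lemma \ref{l:holes} this also holds in $L^1$.

Finitely many matrices $\mathbf e_1\otimes\mathbf e_2+\mathbf e_2\otimes\mathbf e_1$ span the traceless symmetric matrices. So $M$ may be replaced by $w\,\Id/d$ when it is integrated against $D\xi(\cdot/\la)$, uniformly in $\xi$. For $d=1$ this is trivially true. Replacing $A$ by $w\,\Id+2M$ costs at most $C\langle w|z|\rangle/\la$, which tends to zero by Lemma \ref{l:holes}. Hence $A$ may be replaced by $(1+r)w\,\Id$ in \eqref{virial}. Since $\nabla\log\rho=(1+r)\nabla\log m$, the result follows.
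\end{proof}

\section{The case of general initial data}\label{s:gen}

\subsection{The limit at fixed temperature}

\begin{prop}\label{p:eos}
For every $\e\in(0,1)$ there is $\te_\e>0$, depending only on $\e$, $d$ and $\rho$, with the following property. Fix $\te\le\te_\e$, and let $(\mu^N,w^N)$ converge in law to $(\nu,\omega)$ along an admissible sequence, for the weak topology of measures. Then $\nu$ and $\omega$ are almost surely functions, and
\begin{equation}\label{eos}
w_\nu\le\omega\le(1+\e)w_\nu+\e\quad\text{a.e.},\qquad\E\|\omega\|_{L^2}^2<\infty .
\end{equation}
\end{prop}

\begin{proof}
Absolute continuity follows from \eqref{nK} and Lemma \ref{l:holes}. The lower bound is Lemma \ref{l:lower}(i).

\smallskip
\emph{The upper bound.} Fix $a,\kappa>0$. Let $\eta_\sigma$ be a smooth even mollifier supported in $B(0,\sigma)$. Choose $x$ uniformly in $\T^d$, and choose $y_1,\dots,y_k$ independently with density $\eta_\sigma$. Let $U$ be the union of the cubes $\Lambda_j$ of side $L$ centered at $\la(x+y_j)$. The dilates $5\Lambda_j$ are disjoint with probability tending to one as $N\to\infty$.

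By \eqref{nK} and Lemma \ref{l:holes}, the variables $n(\Lambda_j)/L^d$ and $\fint_{\Lambda_j}w$ are uniformly integrable as $N\to\infty$, uniformly in $L$ and $\sigma$. Given $x$ and $X$, they are independent for different $j$. By the weak law of large numbers, the inequalities
\begin{equation}\label{lln}
\Big|\frac{n(U)}{|U|}-\eta_\sigma*\mu^N(x)\Big|\le\kappa,\qquad\Big|\fint_Uw-\eta_\sigma*w^N(x)\Big|\le\kappa
\end{equation}
fail with a probability whose $\limsup$ in $N$ tends to zero as $k\to\infty$, uniformly in $L$ and $\sigma$.

In each $\Lambda_j$ take an optimal configuration of $\lfloor aL^d\rfloor$ points. Divide $\Lambda_j$ into equal subcubes of volume comparable to $c_\e/a$, and mark those containing one of these points. Let $c_\e$ be small, $L$ large and $\sigma$ small. By \eqref{zador}, every configuration that visits all marked subcubes satisfies
$$
\fint_Uw\le(1+\e)Q\rho(x)a^{-r}+\kappa .
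$$
There are $q\le a|U|$ marked subcubes. If at least $a|U|$ particles are placed independently and uniformly in $U$, they visit all of them with probability at least
$$
q!\,\Big(\frac{c\,c_\e}{a|U|}\Big)^q\ge e^{-C_\e a|U|}.
$$
Cut along $\pt U$ and put $H':=\int_{U^c}\rho|z'|^2$. This depends only on the outside particles, and $H\le H'+\int_Uw$ always holds. Setting
$$
\Psi(x):=(1+\e)Q\rho(x)a^{-r}+C_\e\te a,
$$
we obtain, whenever $\#J\ge a|U|$,
$$
\fint_{U^J}e^{-H/\te}\ge\exp\Big(-\frac{H'+(\Psi(x)+\kappa)|U|}\te\Big).
$$
If all cubes are $K$-good, then $H\ge H'+\int_Uw-\beta$ by Lemma \ref{l:cut}. Hence the event
$$
\Big\{\text{all cubes are $K$-good},\ \ \beta\le\kappa|U|,\ \ n(U)\ge a|U|,\ \ \fint_Uw\ge\Psi(x)+3\kappa\Big\}
$$
has Gibbs probability at most $e^{-\kappa|U|/\te}$.

We apply Lemma \ref{l:block} for fixed $y_1,\dots,y_k$. As $N\to\infty$, its error term becomes at most $4\sigma^2e^{C_{k,L}/\te}$. Choose $k$ large, then $K$ large, then $L$ large, and then $\sigma$ small. With \eqref{lln} we get
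$$
\lim_{\sigma\to0}\limsup_{N\to\infty}\ \PP\big(\eta_\sigma*\mu^N(x)>a+\kappa,\ \ \eta_\sigma*w^N(x)>\Psi(x)+4\kappa\big)=0 .
$$
The condition is open, so the same holds for $(\nu,\omega)$. By Lebesgue's differentiation theorem, $\omega\le\Psi$ almost everywhere on $\{\nu>a\}$, simultaneously for all rational $a$. Choose $a_\e$ with $2Qa_\e^{-r}\max\rho\le\e/2$, and let $\te_\e\le\e/(2C_\e a_\e)$. Letting $a\uparrow\min(\nu,a_\e)$ proves the upper bound.

\smallskip
\emph{The $L^2$ bound.} Consider random vector fields $\zeta=\sum_lG_l\xi_l$, where the sum is finite and the $\xi_l$ are smooth. Each $G_l$ is a bounded smooth function, with bounded gradient, of finitely many quantities $\int\vp\,d\mu^N$ and $\int\vp\,w^N$ with $\vp$ smooth. The identity in \eqref{virial}, for the weight $\rho\vp$, gives $|D_{\la\xi_l(\cdot/\la)}G_l|\le C(1+e_N)$. By \eqref{ibp} and Cauchy--Schwarz,
$$
\Big|\E\sum_lG_l\mc V(\xi_l)\Big|\le\Big(C_1\E\int|\zeta|^2d\mu^N\Big)^{1/2}+O\Big(\frac1N\Big).
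$$
Let $Z:=((1+r)\omega-\te\nu)/m$. By Proposition \ref{p:iso}, in the limit
$$
\Big|\E\int\big(Z\dv(m\zeta)+\te\nu\,\zeta\cdot\nabla\log m\big)\Big|\le\Big(C_1\E\int|\zeta|^2\nu\Big)^{1/2}.
$$
The Riesz representation theorem provides a random field $v$, with $\E\int|v|^2\nu\le C_1$, such that almost surely
$$
m\nabla Z=\te\nu\nabla\log m-\nu v .
$$
In particular $Z\in W^{1,1}$. By the upper bound on $\omega$, there is a constant $K$ such that $\omega\le K$ and $Z\le K$ wherever $\nu\ge1$. Thus
$$
|\nabla(Z-K)_+|\le C(1+\sqrt\nu\,|v|),\qquad\omega\le C\big(1+(Z-K)_+\big).
$$
Since $\int\omega\le C_1$ almost surely, Poincar\'e's inequality concludes the proof.
\end{proof}

\subsection{The $H^{-1}$ estimate}

\begin{prop}\label{p:avg}
Assume \eqref{H}, and let $\te\le\te_\e$ and $T>0$. Then
$$
\limsup_{N\to\infty}\frac1T\int_0^T\E\Big[MK_1(\mu^N_t,f_t)+\big|e_N(t)-\mc F[f_t]\big|\Big]dt\le C\sqrt{\e+\te}.
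$$
\end{prop}

\begin{proof}
Let $t$ be uniform in $[\la^{-2},T]$. Along a subsequence realizing the $\limsup$, the triple $(t,\mu^N_t,w^N_t)$ converges in law to some $(t,\nu,\omega)$, and Proposition \ref{p:eos} applies. We write $f=f_t$.

For a weight $a\in\{1,m\}$ let $\mc R_a$ be the inverse of $-\dv(a\nabla\,\cdot\,)$ on functions of zero mean. Define
$$
\vp:=\eta_\sigma*\mc R_a\big(\eta_\sigma*(\mu^N_t-f_t)\big),\qquad\Phi(t):=\frac12\int\vp\,d(\mu^N_t-f_t)\ge0 .
$$
For fixed $\sigma$, all derivatives of $\vp$ are bounded and the second-order It\^o term of $\Phi$ is $O(1/N)$. By \eqref{ito} and \eqref{weak},
$$
\frac d{dt}\E\Phi=\E\Big[-\mc V(\nabla\vp)+(1+r)\int w_f\mc L\vp\Big]+O\Big(\frac1N\Big).
$$
Moreover $\E\Phi(\la^{-2})\to0$ by \eqref{equi}. We integrate in time and use Proposition \ref{p:iso} and the uniform integrability of $e_N$. This gives
\begin{equation}\label{Hm1}
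0\le\E\int\Big((1+r)(w_f-\omega)\,\mc L\vp+\te\nu\,\Delta\vp\Big),
\end{equation}
where $\vp$ is now built from $\nu-f$.

Take first $a=1$, and let $u:=\eta_\sigma*(\nu-f)$. Then $\|\mc L\vp\|_2\le C\|u\|_2$ and $\int\nu\Delta\vp\le-\|u\|_2^2+C\|u\|_2$. So \eqref{Hm1} gives $\te^2\E\|u\|_2^2\le C(1+\E\|\omega\|_2^2)$, uniformly in $\sigma$. Therefore $\E\|\nu\|_2^2<\infty$.

We can now take $a=m$ and let $\sigma\to0$, so that \eqref{Hm1} holds with $\vp=\mc R_m(\nu-f)$. Then
$$
\mc L\vp=-\frac{\nu-f}m,\qquad\Delta\vp=\mc L\vp-\nabla\log m\cdot\nabla\vp .
$$
By compactness, $\|\nabla\vp\|_2\le\kappa\|\nu-f\|_2+C_\kappa\|\nu-f\|_1$ for every $\kappa>0$. Since $\|\nu-f\|_1\le2$,
$$
\int\nu\Delta\vp\le-c\|\nu-f\|_2^2+C\|\nabla\vp\|_2\big(1+\|\nu-f\|_2\big)\le C .
$$
By \eqref{eos}, the product $(\omega-w_\nu)(\nu-f)$ is nonpositive where $\nu\le f$, and at most $C\e\nu$ elsewhere. Since $w_\nu$ is decreasing in $\nu$, \eqref{Hm1} becomes
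$$
\E\int|w_\nu-w_f|\,|\nu-f|\le C(\e+\te).
$$
Let $\kappa$ be small. Where $|\nu-f|\ge\kappa$, the integrand is at least $c\kappa(|\nu-f|+|w_\nu-w_f|)$. Elsewhere both differences are at most $C\kappa$. Taking $\kappa=c\sqrt{\e+\te}$ and using \eqref{eos} again, we obtain
$$
\E\big(\|\nu-f\|_1+\|\omega-w_f\|_1\big)\le C\sqrt{\e+\te},
$$
which implies the result.
\end{proof}

\subsection{Convergence for all times}

\begin{proof}[Proof of Theorem \ref{main1}]
Here $o(1)$ refers to $N\to\infty$ followed by $\te\to0$. Fix $T>t_0$. Proposition \ref{p:avg} and the equicontinuity \eqref{equi} give
$$
\sup_{t\le T}\E\,MK_1(\mu^N_t,f_t)=o(1).
$$
By the Markov property and Lemma \ref{l:apriori}, $\E e_N(t)\le\E\,\mc S(X(t'))$ whenever $t'\le t$. Let $t\ge t_0$, $\bar t:=\min(t,T)$ and $0<\kappa<t_0$. We average this inequality over $t'\in[\bar t-\kappa,\bar t]$. We then use Proposition \ref{p:avg}, the last bound in \eqref{nK}, and the monotonicity of $\mc F[f_t]$. The result is
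$$
\E e_N(t)\le\mc F[f_{\bar t-\kappa}]+o(1),\qquad\text{uniformly in }t\ge t_0 .
$$
As $\kappa$ is arbitrary, $\E\int d\mc K^N\le o(1)$ uniformly on $[t_0,T]$. Lemma \ref{l:lower}(ii) gives the conclusion on this interval.

For $t\ge T$ we apply the same lemma with $f=f_\infty$. Then $\psi$ is constant, so
$$
\E\int d\mc K^N=\E e_N(t)-\mc F[f_\infty]\le\mc F[f_T]-\mc F[f_\infty]+o(1).
$$
Since $f_t\to f_\infty$ and $\mc F[f_t]\to\mc F[f_\infty]$, we conclude by letting $T\to\infty$.
\end{proof}

\section{The case of well-prepared initial data}\label{s:wp}

Proposition \ref{p:eos} is not available when $\te_N\to0$, but Proposition \ref{p:iso} is. We combine it with a relative energy computation, of the kind used in \cite{LT} and, for Laguerre cells, in \cite{GMN}.

\begin{proof}[Proof of Theorem \ref{main2}]
For $\la^{-2}\le t\le T$ define
$$
\mc Y(t):=\mc G(t)+\E\int\psi_t\,d\mu^N_t-(1+r)\mc F[f_t]\ \ge\ \E\int d\mc K^N_t .
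$$
By Lemma \ref{l:apriori}, \eqref{equi} and the assumptions, $\mc Y(\la^{-2})\le o(1)$. For the same reasons, $\E\int d\mc K^N_t\le o(1)$ for $t\le\la^{-2}$.

Expanding $\frac1N\E\sum_i|\la v_i+\nabla\psi(x^i)|^2\ge0$ and using \eqref{ibp} with $G=1$, we find
$$
-\mc I\le2\,\E\,\mc V(\nabla\psi)+\E\int|\nabla\psi|^2d\mu^N .
$$
Also $\frac d{dt}\mc F[f_t]=-\int\psi\,\pt_tf=(1+r)\int w_f\mc L\psi$. Hence, by \eqref{ito} and \eqref{weak},
\begin{align*}
\mc Y'&=-\mc I-\E\,\mc V(\nabla\psi)+\E\int\pt_t\psi\,d\mu^N-(1+r)^2\int w_f\mc L\psi\\
&\le\E\,\mc V(\nabla\psi)+(1+r)\,\E\int\psi\,\mc L\psi\,d\mu^N-(1+r)^2\int w_f\mc L\psi\\
&=(1+r)\,\E\int\mc L\psi\,d\mc K^N+\e_N(t).
\end{align*}
Here $\int_{\la^{-2}}^T|\e_N|\,dt\to0$, by Proposition \ref{p:iso} and because $\te_N\to0$.

Lemma \ref{l:lower}(ii), with $\chi=C_T-\mc L\psi$, gives $\int\mc L\psi\,d\mc K^N\le C_T\int d\mc K^N+o(1)$. By Gronwall's lemma, $\mc Y\le o(1)$ on $[\la^{-2},T]$. Lemma \ref{l:lower}(ii) then gives the conclusion on $[0,T]$, and also $\mc G(T)\to\mc F[f_T]$. For $t\ge T$ we have $\E e_N(t)\le\mc G(T)$, and we finish as in the proof of Theorem \ref{main1}.
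\end{proof}

\section{The case of very low temperature}\label{s:cold}

We now prove Theorem \ref{main3}, in the dilated variables. Thus $N=\la^2$ and $0\le s\le\la^2$. Constants are also independent of $\e$ and of the parameter $\eta$ below.

\subsection{The energy near the lattice}

The initial lattice has unit density and converges to a regular triangular lattice. Its cells converge to regular hexagons, whose second moment is $Q$. So the data satisfy \eqref{H} and are well prepared.

Let $u(x)$ be the displacement of the particle that starts at $x$. Extend $u$ affinely to each lattice triangle $\mathsf t$, and call its gradient $Du_{\mathsf t}$. If $|Du|\le2\eta_0$, with $\eta_0$ small, all deformed triangles are acute. Each point is then nearest to a vertex of its own triangle. With $\phi(x):=\cos2\pi x_1$, this gives
$$
H=\sum_{\mathsf t}\Big(\tfrac12W_N(Du_{\mathsf t})+\e\,\Psi_{\mathsf t}(y_{\mathsf t},Du_{\mathsf t})\Big),\qquad\Psi_{\mathsf t}(y,F)=\tfrac12\phi(y)W_N(F)+O(\la^{-1}).
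$$
Here $W_N(F)$ is the second moment of the cell of the lattice deformed by $\Id+F$, and $\la y_{\mathsf t}$ is the barycenter of the deformed triangle. The error is measured in $C^3$. The function $\Psi_{\mathsf t}$ depends only on which of the two orientations $\mathsf t$ has.

The functions $W_N$ converge smoothly to the function $W$ of the regular lattice. By \cite[Theorem 1.2]{CGI2}, rescaled to unit density,
$$
W(F)=Q\Big(1+2\tr F+(\tr F)^2+\tfrac75\det F+\tfrac3{10}|F|^2\Big)+O(|F|^3).
$$
By periodicity, $Du$ and $\det Du$ have zero integral. So $\sum\frac12W_N(Du_{\mathsf t})$ has no linear term, and its Hessian $\mc H$ at $u=0$ satisfies
\begin{equation}\label{hess}
(\mc Hu,u)=Q\int\Big(2(\dv u)^2+\big(\tfrac35+o(1)\big)|Du|^2\Big).
\end{equation}
The term $\frac35|Du|^2$ is the resistance to shear that is missing from \eqref{pde}.

Let $\e\le\eta\le\min(\eta_0,\sqrt\e)$. Let $\chi$ be a cutoff equal to one on $\{|F|\le1\}$ and supported in $\{|F|\le2\}$. Let $\widetilde W_N$ be $W_N$ minus its second-order Taylor polynomial, and set
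$$
R_{\mathsf t}(y,F):=\tfrac12\chi(F/\eta)\widetilde W_N(F)+\e\chi(F/\eta_0)\Psi_{\mathsf t}(y,F),\qquad R(u):=\sum_{\mathsf t}R_{\mathsf t}(y_{\mathsf t},Du_{\mathsf t}).
$$
Then $|\pt_F^2R_{\mathsf t}|\le C\eta$, and all other derivatives of order one or two are at most $C\e$. From now on $u$ is the solution of
\begin{equation}\label{mod}
du=-\big(\mc Hu+\nabla R(u)\big)ds+\sqrt{2\te}\,dB,\qquad u(0)=0 .
\end{equation}
It agrees with the true displacement as long as $|Du|\le\eta$.

\subsection{Linear estimates}

Let $\|\cdot\|_p$ be the norm of $L^p([0,\la^2];\ell^p)$, and let $[v]_p:=\|Dv\|_p+\la^{-1}\|v\|_p$. Note that $\|1\|_p\approx\la^{4/p}$.

\begin{lem}\label{l:lin}
Let $\pt_sv+\mc Hv=D^*G+g$ with $v(0)=0$. Then, for $p\in\{2,5\}$,
$$
[v]_p\le C\big(\|G\|_p+\la\|g\|_p\big),\qquad\sup_s\|v(s)\|_{\ell^2}\le C\big(\|G\|_2+\la\|g\|_2\big).
$$
If $G=0$, then also $[v]_5\le C\|g\|_2$ and $\|Dv\|_\infty\le C\la^{1/5}\|g\|_5$.
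\end{lem}

\begin{proof}
The symbol of $\mc H$ is a Hermitian trigonometric polynomial. By \eqref{hess}, it is comparable to the squared modulus of the frequency on the Brillouin zone. The Marcinkiewicz multiplier theorem shows that $D(\pt_s+\mc H)^{-1}D^*$ is bounded on $L^p$, uniformly in $N$. The kernel $K_s$ of $e^{-s\mc H}$ obeys the usual parabolic bounds
$$
\|DK_s\|_{\ell^q}+\la^{-1}\|K_s\|_{\ell^q}\le C(1+s)^{\frac1q-\frac32},\qquad s\le\la^2 .
$$
Thus $[K]_1\le C\la$, $[K]_{10/7}\le C$ and $[K]_{5/4}\le C\la^{1/5}$. Young's inequality gives all the remaining bounds except the one in $\ell^2$, which is the energy estimate.
\end{proof}

If $v=u-\tilde u$, then $\nabla R(u)-\nabla R(\tilde u)=D^*G+g$ with
\begin{equation}\label{absorb}
\|G\|_p+\la\|g\|_p\le C\eta\,[v]_p .
\end{equation}
For small $\eta$, such terms can be absorbed in Lemma \ref{l:lin}.

\subsection{Persistence of the crystal}

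\begin{proof}[Proof of Theorem \ref{main3}]
\emph{Fluctuations of the strain.} Add $\int_0^sg$ to the Brownian path in \eqref{mod}, and let $v$ be the resulting change in $u$. Lemma \ref{l:lin} and \eqref{absorb} give $[v]_5\le C\sqrt\te\|g\|_2$. The equation bounds $|\pt_sDv_{\mathsf t}|$ by a constant times the nearby values of $|Dv|+\la^{-1}|v|+\sqrt\te|g|$. Integrating over a unit time interval, we get $\|Dv\|_\infty\le C\sqrt\te\|g\|_2$. By Gaussian concentration,
\begin{equation}\label{conc}
\PP\big(|Du_{\mathsf t}(s)-\E Du_{\mathsf t}(s)|>\eta/4\big)\le Ce^{-c\eta^2/\te}.
\end{equation}

\emph{The mean strain.} Let $b$ be an edge vector of the lattice. Let $\tilde u$ solve \eqref{mod} with the same noise, but with $R_{\mathsf t}(y+b/\la,F)$ in place of $R_{\mathsf t}(y,F)$. Then $\tilde u$ has the law of $u(\cdot+b)$. The first derivatives of $R_{\mathsf t}$ have changed by $O(\e/\la)$, so Lemma \ref{l:lin} and \eqref{absorb} give
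$$
[u-\tilde u]_5\le C\e\la^{-1/5}.
$$
Consequently the difference of $\E\,\pt_FR_{\mathsf t}(y_{\mathsf t},Du_{\mathsf t})$ between the triangles $\mathsf t+b$ and $\mathsf t$ has $L^5$ norm at most $C\e\la^{-1/5}$.

The operator $D^*$ is a finite combination of such differences, because it annihilates fields that depend only on the orientation of the triangle. The part of $\nabla R$ that comes from $\pt_yR_{\mathsf t}$ is $O(\e/\la)$ pointwise. Hence $\|\E\nabla R(u)\|_5\le C\e\la^{-1/5}$. The last bound of Lemma \ref{l:lin}, applied to $\E u$, yields
$$
\|\E Du\|_\infty\le C\e .
$$

Choose $\eta=C_2\e$ with $C_2$ large, and then $\e_0$ small. Then $|\E Du|\le\eta/4$. Since $\te\log N\le\e^2$, the right side of \eqref{conc} is at most $CN^{-4}$. We take a union bound over the $2N$ triangles and the times in $N^{-1}\mathbb Z\cap[0,\la^2]$. Between these times the drift is bounded as long as $|Du|\le\eta$, and all Brownian increments are $o(1)$ with probability tending to one. So, with probability tending to one, $|Du|\le\eta$ on all of $[0,\la^2]$, and $u$ is the true displacement.

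\emph{The response to the density.} Let $\bar u$ and $Z$ solve
$$
\pt_s\bar u+\mc H\bar u=-\nabla R(0),\qquad dZ+\mc HZ\,ds=\sqrt{2\te}\,dB,
$$
with zero initial data. We have $[\bar u]_2\le C\e\la^2$, and $\E(|DZ|^2+\la^{-2}|Z|^2)\le C\te$ at every point. Apply Lemma \ref{l:lin} and \eqref{absorb} to $u-\bar u-Z$. We get first $\E[u]_2^2\le C(\e^2+\te)\la^4$, and then
$$
\sup_s\ \frac1N\,\E\sum_x\Big|\frac{u-\bar u}\la\Big|^2\le C(\e^4+\te).
$$
The force $-\nabla R(0)$ contains only the frequencies $\pm(2\pi/\la,0)$. Since $W(0)=Q$ and $DW(0)=2Q\,\Id$, it equals $\e\la^{-1}(Q\nabla\phi(x/\la)+o(1))$. By \eqref{hess}, $\bar u(s,x)/\la=\bar U(s/\la^2,x/\la)+o(1)$, where
$$
\pt_t\bar U=\tfrac{13}5Q\,\Delta\bar U+\e Q\nabla\phi,\qquad\text{that is,}\qquad \bar U=\frac{5\e}{13}\Big(1-e^{-\frac{52}5\pi^2Qt}\Big)\frac{\nabla\phi}{4\pi^2}.
$$
A Taylor expansion gives $\E\int\phi\,d\mu^N_t=\int\nabla\phi\cdot\bar U+O(\e^2)+o(1)$. This is the claim, since $\int|\nabla\phi|^2=2\pi^2$.

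\emph{All times when $\te=0$.} The lattice and $\rho$ are invariant under $x\mapsto-x$, so $u$ is odd. Hence $u$, $\tilde u=u(\cdot+b)$ and $\bar u$ have zero mean. On fields of zero mean, the kernel bounds in Lemma \ref{l:lin} extend to $s\ge\la^2$ with a factor $e^{-cs/\la^2}$. So the lemma holds on $[0,\infty)$, once each space-time norm is replaced by its supremum over time intervals of length $\la^2$. The last two steps then apply for all $s\ge0$.
\end{proof}

For comparison, inserting $f=1+\e f_1+O(\e^2)$ into \eqref{pde} gives $\pt_tf_1=Q\Delta(2f_1-\phi)$. This yields the coefficient stated after Theorem \ref{main3}.

\appendix
\section{Divergence-free fields do not concentrate}

The next lemma is related to Serre's compensated integrability \cite{S} and to the work of De Philippis and Rindler \cite{DR}. We need to allow an error $E$ that has no sign and is controlled only in $L^1$. The heat flow has also been used to study such concentration problems by Gennaioli and Rindler \cite{GR}.

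\begin{lem}\label{l:app}
On a flat torus, let $w\ge0$ be a smooth function, and let $A,E$ be smooth matrix fields with $A$ symmetric, $A\ge w\,\Id$ and $\dv(A-E)=0$. Set $W:=\tr A+|E|+1$ and assume $\fint W\le b$. Then, for $0<\gamma<1$, $K_0\ge0$, $K_1>b$ and $K>e^2K_1$,
$$
\fint w\,1_{\{w>K\}}\le\fint(|E|-K_0)_++b\Big(\frac{K_0}{K_1}+\gamma+\frac{C_d}{\gamma^2\log(K/K_1)}\Big).
$$
\end{lem}

\begin{proof}
Let $S:=A-E$, so that $|S|\le W$. Extend each of $w$, $|E|$, $S$ and $W$ to times $\sigma>0$ by the heat flow. Then
$$
\frac d{d\sigma}\fint\frac{|S|^2}W=-2\fint W\Big|\nabla\frac SW\Big|^2 .
$$
The constraint $\dv S=0$ persists, and it reads $(S/W)\nabla W=-W\dv(S/W)$. On the space-time set $\Omega:=\{w\ge|E|+\gamma W\}$, the symmetric part of $S/W$ is at least $\gamma\,\Id$. There we have $\gamma|\nabla W|\le C_dW|\nabla(S/W)|$, and therefore
\begin{equation}\label{carleson}
\int_0^\infty\fint1_\Omega\frac{|\nabla W|^2}W\,d\sigma\le\frac{C_db}{\gamma^2}.
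\end{equation}

Take $T$ so large that $W<K_1$ everywhere at time $T$. Let $B$ be a Brownian motion with generator $\Delta$ and uniform starting point. Evaluated at $(T-\tau,B_\tau)$, our fields are bounded continuous martingales for $0\le\tau\le T$. Their final values are the original fields at a uniform point.

Let $\tau_1$ be the first time at which $W=K_1$, so that $\PP(\tau_1\le T)\le b/K_1$. Let $\tau_2\ge\tau_1$ be the first time at which either $w\le|E|+\gamma W$ or $W=K$. Call $\mc E_1$ and $\mc E_2$ the two corresponding events. If the final value of $w$ exceeds $K$, one of them occurs.

By optional stopping,
$$
\E[w_{\rm final};\mc E_1]\le\E\big[|E|_{\rm final}+\gamma W_{\rm final};\mc E_1\big]\le\fint(|E|-K_0)_++\frac{K_0b}{K_1}+\gamma b,
$$
and $\E[w_{\rm final};\mc E_2]\le K\,\PP(\mc E_2)$. Between $\tau_1$ and $\tau_2\wedge T$ the path stays in $\Omega$. Apply It\^o's formula on this interval to the nonnegative function $W\log(W/K_1)-W+K_1$, which vanishes at $\tau_1$. By \eqref{carleson},
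$$
K\big(\log(K/K_1)-1\big)\,\PP(\mc E_2)\le C_db\,\gamma^{-2}.
$$
Adding the two contributions proves the lemma.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AI} A. D. Ayd\i n, M. Iacobelli, Local crystallization in three-dimensional quantization, arXiv:2610.28547.
\bibitem{BJR} G. Bouchitt\'e, C. Jimenez, M. Rajesh, Asymptotique d'un probl\`eme de positionnement optimal, C. R. Math. Acad. Sci. Paris 335 (2002).
\bibitem{BL} P. Butt\`a, J. L. Lebowitz, Hydrodynamic limit of Brownian particles interacting with short and long range forces, J. Stat. Phys. 94 (1999).
\bibitem{CGI1} E. Caglioti, F. Golse, M. Iacobelli, A gradient flow approach to quantization of measures, Math. Models Methods Appl. Sci. 25 (2015).
\bibitem{CGI2} E. Caglioti, F. Golse, M. Iacobelli, Quantization of measures and gradient flows: a perturbative approach in the 2-dimensional case, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018); arXiv:1607.01198.
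\bibitem{DR} G. De Philippis, F. Rindler, On the structure of $\mc A$-free measures and applications, Ann. of Math. 184 (2016).
\bibitem{GMN} T. O. Gallou\"et, Q. M\'erigot, A. Natale, Convergence of a Lagrangian discretization for barotropic fluids and porous media flow, SIAM J. Math. Anal. 54 (2022).
\bibitem{GR} L. Gennaioli, F. Rindler, Concentration phenomena and the Vanishing Mass Conjecture, arXiv:2608.20899.
\bibitem{G} A. Gersho, Asymptotically optimal block quantization, IEEE Trans. Inform. Theory 25 (1979).
\bibitem{GL} S. Graf, H. Luschgy, \emph{Foundations of Quantization for Probability Distributions}, Lecture Notes in Math. 1730, Springer, 2000.
\bibitem{GPV} M. Z. Guo, G. C. Papanicolaou, S. R. S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions, Comm. Math. Phys. 118 (1988).
\bibitem{I} M. Iacobelli, Asymptotic analysis for a very fast diffusion equation arising from the 1D quantization problem, Discrete Contin. Dyn. Syst. 39 (2019).
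\bibitem{IPS} M. Iacobelli, F. S. Patacchini, F. Santambrogio, Weighted ultrafast diffusion equations: from well-posedness to long-time behaviour, Arch. Ration. Mech. Anal. 232 (2019).
\bibitem{LT} C. Lattanzio, A. E. Tzavaras, Relative entropy in diffusive relaxation, SIAM J. Math. Anal. 45 (2013).
\bibitem{LX} S. Luo, B. Xie, On sharp stability of the BCC quantizer, arXiv:2610.26553.
\bibitem{S} D. Serre, Divergence-free positive symmetric tensors and fluid dynamics, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018).
\bibitem{U} K. Uchiyama, Pressure in classical statistical mechanics and interacting Brownian particles in multi-dimensions, Ann. Henri Poincar\'e 1 (2000).
\bibitem{Va} S. R. S. Varadhan, Scaling limits for interacting diffusions, Comm. Math. Phys. 135 (1991).
\bibitem{ZF} R. Zamir, M. Feder, On lattice quantization noise, IEEE Trans. Inform. Theory 42 (1996).
\end{thebibliography}

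\end{document}
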